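\documentclass[12pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\asc}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\nmin}{n_{\min}}
\newcommand{\ngeo}{n_{\mathrm{geo}}}

\begin{document}

\title[Realizable Triangulations of Surfaces with Few Vertices]{Realizable
  Triangulations of Surfaces with Few Vertices:\\
  Reaching Quadratic Genus using Chords of an Exponential Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We show that the closed orientable surface of genus $g$ has a
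  triangulation with fewer than $\sqrt{24g}+10$ vertices that admits a
  polyhedral embedding in $\R^3$. Up to an additive constant, this is
  $\sqrt2$ times the number of vertices needed for a combinatorial
  triangulation. The best previous bound was $O(g/\log g)$. It follows
  that the largest genus of a polyhedral surface with $n$ vertices is
  $\Theta(n^2)$. The same coordinates give quadratically many almost
  disjoint triangles on $n$ points. In the other direction, we show
  that along an infinite sequence of genera almost all minimal vertex
  triangulations are non-realizable.
\end{abstract}

\maketitle

Schewe \cite{Schewe} proved that none of the $59$ triangulations of
the surface of genus $6$ with $12$ vertices can be embedded in $\R^3$
with straight edges and flat triangles. Bokowski and Guedes de
Oliveira \cite{BGO} had earlier shown this for one of them. (Surfaces
in this article are closed, connected and orientable.) To put the
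result in context, let $\nmin(g)$ be the least number of vertices of a
triangulation of the surface of genus $g$, and let $\ngeo(g)$ be the
least number for a triangulation that has such a polyhedral embedding.
Jungerman and Ringel \cite{JR} showed that $\nmin(2)=10$ and
\[
  \nmin(g)=\Bigl\lceil \tfrac12\bigl(7+\sqrt{1+48g}\,\bigr)\Bigr\rceil
  \qquad\text{for } g\neq 2 .
\]
The two numbers agree for $g\leq5$; see Hougardy, Lutz, and Zelke
\cite{HLZ} and the references given there. Schewe's theorem states
that $\ngeo(6)>\nmin(6)$.

How far apart can they be? Schewe points out the wide gap between the
known bounds, and it is the central problem of Ziegler's lectures
\cite{Ziegler}. McMullen, Schulz, and Wills \cite{MSW} found
polyhedral surfaces with $n$ vertices and genus of order $n\log n$ in
1983, that is, with $O(g/\log g)$ vertices. Further constructions were
given in \cite{Ziegler} and \cite{RZ}. To our knowledge this order of
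growth has not been improved, whereas $\nmin(g)$ has order $\sqrt g$.

Our main result determines the order of $\ngeo(g)$. We show that
$\ngeo(g)<\sqrt2\,\nmin(g)+6$ for every $g$. Thus the
non-realizability found by Schewe never costs more than a constant
factor in the number of vertices. The surfaces and their coordinates
are explicit, and the proof does not need a computer. We also extend
the non-realizability itself, in an ``almost all'' form, to infinitely
many genera.

The closest relative of our construction is due to Nevo, Santos, and
Wilson \cite{NSW}. To produce many triangulated $3$-spheres, they cut
a join of two paths, or the boundary of a cyclic polytope, into
linearly many strips and replace each strip by a cone over its
boundary. We use the same kind of combinatorial pattern, with one new
vertex per strip. Their strips are only treated topologically; their
geometric version uses other regions and has exponent $3/2$ in place
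of $2$. Our two new ingredients are coordinates that realize such
strips geometrically, and a closed surface inside the resulting
complex.

\section{Results}
\label{sec:results}

\begin{theorem}\label{thm:main}
  Let $n\geq8$ be divisible by $4$, and let $g$ be an integer with
  \[
    0\leq g\leq \frac{(n-6)^2}{24}.
  \]
  Then the surface of genus $g$ has a triangulation with at most $n$
  vertices that admits a polyhedral embedding in $\R^3$. Consequently,
  for all $g\geq0$,
  \[
    \nmin(g)\;\leq\;\ngeo(g)\;<\;\sqrt{24g}+10\;<\;\sqrt2\,\nmin(g)+6 .
  \]
\end{theorem}

A triangulated surface with $n$ vertices has genus at most
$(n-3)(n-4)/12$. So we reach asymptotically one half of the
combinatorial maximum. Table~\ref{tab:genus} compares some values. Its
second column lists the surfaces of McMullen, Schulz, and Wills with
$2^k$ vertices and genus $1+(k-4)2^{k-3}$, as described in
\cite{Ziegler}. For $n=36$ the theorem gives genus $37$, which already
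exceeds the number of vertices.

\begin{table}[htbp]
  \caption{Genus of surfaces with $n$ vertices}
  \label{tab:genus}
  \centering
  \begin{tabular}{rrrr}
    \toprule
    $n$ & \cite{MSW,Ziegler} & Theorem~\ref{thm:main} & combinatorial maximum\\
    \midrule
    16 & 1 & 4 & 13\\
    32 & 5 & 28 & 67\\
    64 & 17 & 140 & 305\\
    128 & 49 & 620 & 1\,291\\
    1\,024 & 769 & 43\,180 & 86\,785\\
    \bottomrule
  \end{tabular}
\end{table}

In Section~\ref{sec:construction} we define a two-dimensional
simplicial complex $\asc{K}_P$ for every integer $P\geq2$. The theorem
follows from two facts about this complex, one geometric and one
combinatorial.

\begin{proposition}\label{prop:embedding}
  The complex $\asc{K}_P$ admits a polyhedral embedding in $\R^3$.
\end{proposition}

\begin{proposition}\label{prop:surfaces}
  Let $u\geq1$ and $P\geq u+2$ be integers of the same parity, and put
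  \[
    G=\tfrac12\bigl((2u-1)(P-2)-u^2\bigr).
  \]
  For every integer $g$ with $0\leq g\leq G$, some subcomplex of
  $\asc{K}_P$ with at most $2P+2u$ vertices is a surface of genus $g$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $u=\lfloor n/6\rfloor\geq 1$ and $P=n/2-u$, so that $2P+2u=n$.
  The number $P-u=n/2-2u$ is positive and even. Hence
  Proposition~\ref{prop:surfaces} applies, and $G$ is an integer.
  Substituting for $P$ gives
  \[
    24\,G=(n-6)^2-3-(n-6u-3)^2 .
  \]
  As $n-6u\in\{0,2,4\}$, the last square is $1$ or $9$. Therefore
  $G=\lfloor (n-6)^2/24\rfloor$. Together with
  Proposition~\ref{prop:embedding} this proves the first statement.

  For the second, let $n$ be the least multiple of $4$ with
  $n\geq\sqrt{24g}+6$. Then $n\geq 8$ and
  $\ngeo(g)\leq n<\sqrt{24g}+10$. The last inequality of the theorem
  follows from $\nmin(g)>\sqrt{12g}+7/2$.
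\end{proof}

Two triangles in $\R^3$ are called \emph{almost disjoint} if they are
disjoint or meet only in a common vertex. Kalai and, independently,
Ziegler asked how many pairwise almost disjoint triangles can be
spanned by $n$ points (see \cite{SW}). Counting edges gives the upper
bound $n(n-1)/6$. K\'arolyi and Solymosi \cite{KS} constructed
$\Omega(n^{3/2})$ such triangles. Proposition~\ref{prop:embedding}
settles the order of magnitude here as well.

\begin{theorem}\label{thm:almostdisjoint}
  If $n$ is a positive multiple of $6$, then there are $n$ points in
  $\R^3$ that span $n^2/12$ pairwise almost disjoint triangles.
\end{theorem}

Our last result concerns triangulations with exactly $\nmin(g)$
vertices. It is a short combination of known counting methods with a
theorem of Grannell and Knor.

\begin{theorem}\label{thm:almostall}
  There is an infinite sequence of genera along which the proportion
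  of realizable types, among all combinatorial types of minimal vertex
  triangulations, tends to $0$.
\end{theorem}

We prove Proposition~\ref{prop:embedding} and
Theorem~\ref{thm:almostdisjoint} in Section~\ref{sec:construction},
Proposition~\ref{prop:surfaces} in Section~\ref{sec:surfaces}, and
Theorem~\ref{thm:almostall} in Section~\ref{sec:minimal}.

\section{The Main Construction}
\label{sec:construction}

The idea is to place a vertex $i$ at $(R^i,R^{-i},i)$ for a large
number $R$. For $i<j<k$, look horizontally from the vertex $j$ at the
segment from $i$ to $k$. We see it in a direction $(x,y)$ with $x/y$
roughly $R^{i+k}$. This direction depends essentially only on the sum
$i+k$. So segments with different sums lie in different wedges around
the curve, like the pages of an open book around its binding. A point
at infinity in a direction between two consecutive pages can be joined
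to both pages without creating intersections.

\subsection{Simplicial Complexes}

Suppose that the vertices of a simplicial complex have been mapped to
$\R^3$. The \emph{open simplex} of a non-empty face is the set of
convex combinations of the images of its vertices with all
coefficients positive.

\begin{definition}[Embedding]
  The map is a \emph{polyhedral embedding} if distinct faces have
  disjoint open simplices. A complex is \emph{realizable} if it has a
  polyhedral embedding.
\end{definition}

In a polyhedral embedding the vertices of each face are affinely
independent, since an affine dependence would give two subfaces whose
open simplices meet. Hence the definition says exactly that the
piecewise linear extension of the map is injective.

\subsection{Chords and Pages}

Fix $P\geq2$. A \emph{chord} is a pair of integers
$1\leq i<k\leq 2P$. We write it as $[i,k]$, call $k-i$ its
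\emph{length}, and also regard it as a real interval. For
$2\leq d\leq 2P$, \emph{page $d$} consists of the chords with
\[
  i+k\in\{2d-1,\,2d\}.
\]
Every chord lies on exactly one page. Ordered by length, the chords of
page $d$ form an initial part of the chain
\[
  [d-1,d]\subset[d-1,d+1]\subset[d-2,d+1]\subset[d-2,d+2]\subset\dotsb .
\]
Two consecutive chords of this chain share an endpoint. They are sides
of a triangle whose third side has length $1$. Such zigzags are
familiar from book embeddings of complete graphs \cite{BK}.

\begin{definition}
  The complex $\asc{K}_P$ has the vertices $1,\dotsc,2P$ and
  $b_1,\dotsc,b_{2P}$. It consists of the following triangles and
  their faces:
  \begin{enumerate}[(T1)]
  \item $\{i,i+1,b_d\}$ for all $1\leq i<2P$ and $1\leq d\leq 2P$;
  \item $\{i,k,b_{d-1}\}$ and $\{i,k,b_d\}$ for every chord $[i,k]$ of
    length at least $2$, where $d$ is its page;
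  \item the triangles spanned by two consecutive chords of a page.
  \end{enumerate}
\end{definition}

The edges of $\asc{K}_P$ are the chords and the pairs $\{i,b_d\}$.
Each chord of length at least $2$ is the longest side of exactly one
triangle of type (T3).

\subsection{Coordinates}

Put $\rho=8P$. Let $\gamma\colon[1,2P]\to\R^2$ be the map that is
affine between consecutive integers and satisfies
\[
  \gamma(i)=(\rho^{2i},\rho^{-2i}) .
\]
Let $\beta_d=(\rho^{4d+1},1)$, and let $W_d\subset\R^2$ be the open
cone spanned by $\beta_{d-1}$ and $\beta_d$. These cones are pairwise
disjoint, and they miss all of the rays $\R_{\geq0}\beta_c$. In terms
of the linear forms $f_c(x,y)=x-\rho^{4c+1}y$ we have
\[
  W_d=\{f_{d-1}>0>f_d\}.
\]
For a chord $e=[i,k]$ and $i\leq t\leq k$, define
\[
  \delta_e(t)=\frac{(k-t)\,\gamma(i)+(t-i)\,\gamma(k)}{k-i}-\gamma(t).
\]
This is the horizontal displacement, at height $t$, of the chord from
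the polygonal curve $t\mapsto(\gamma(t),t)$.

\begin{lemma}\label{lem:wedge}
  Let $e=[i,k]$ be a chord on page $d$, and let $i<t<k$.
  \begin{enumerate}[a)]
  \item If $e$ has length at least $2$, then $\delta_e(t)\in W_d$.
  \item If $e'$ is a longer chord on the same page, then
    $\delta_{e'}(t)-\delta_e(t)\in W_d$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  a) Let $j$ be an integer with $i<j<k$. Then
  \begin{align*}
    (k-i)\,f_c\bigl(\delta_e(j)\bigr)
    ={}&(k-j)\bigl(\rho^{2i}-\rho^{4c+1-2i}\bigr)
       +(j-i)\bigl(\rho^{2k}-\rho^{4c+1-2k}\bigr)\\
       &-(k-i)\bigl(\rho^{2j}-\rho^{4c+1-2j}\bigr).
  \end{align*}
  The six exponents are distinct integers. The six coefficients are
  non-zero integers whose absolute values sum to $4(k-i)<\rho$. So the
  term with the largest exponent determines the sign. That term is
  $(j-i)\rho^{2k}$ if $i+k\geq 2c+1$, and it is
  $-(k-j)\rho^{4c+1-2i}$ if $i+k\leq 2c$. The first case occurs for
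  $c=d-1$ and the second for $c=d$. Hence $\delta_e(j)\in W_d$.

  The map $\delta_e$ is affine between consecutive integers and
  vanishes at $i$ and $k$. Since $W_d$ is a convex cone, the claim
  follows for all $i<t<k$.

  b) The difference $\delta_{e'}-\delta_e$ is affine on $e$, because
  $\gamma(t)$ cancels. At the two endpoints of $e$ it agrees with
  $\delta_{e'}$, so by a) its values there lie in $W_d\cup\{0\}$. At
  least one endpoint of $e$ is interior to $e'$, and the value at that
  endpoint lies in $W_d$. The claim follows.
\end{proof}

\subsection{Embedding}

\begin{proof}[Proof of Proposition~\ref{prop:embedding}]
  We claim that
  \begin{equation}\label{eq:coordinates}
    i\longmapsto\frac{(\rho^{2i},\,i,\,1)}{\rho^{2i}+\rho^{-2i}},
    \qquad
    b_d\longmapsto\frac{(\rho^{4d+1},\,0,\,0)}{\rho^{4d+1}+1}
  \end{equation}
  is a polyhedral embedding of $\asc{K}_P$.

  We first change the projective chart. In $\R^4$, with coordinates
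  $(x,y,z,w)$, represent the vertex $i$ by $(\gamma(i),i,1)$ and the
  vertex $b_d$ by $(\beta_d,0,0)$. All these vectors have $x+y>0$.
  Scaling them to $x+y=1$ and omitting $y$ gives
  \eqref{eq:coordinates}. So we have to show that distinct faces span
  disjoint relatively open cones in $\R^4$. The faces $\{b_d\}$ give
  distinct rays in the hyperplane $w=0$. Every other face contains one
  of the vertices $1,\dotsc,2P$, so its open cone lies in $w>0$. We
  may therefore intersect these cones with $w=1$. There the vertex $i$
  is the point $(\gamma(i),i)$, and adding $b_d$ to a face means
  adding all positive multiples of $(\beta_d,0)$ to its open simplex.

  It suffices to show that the resulting sets are disjoint in each
  plane $z=t$ with $1\leq t\leq 2P$. Fix $t$, and take $\gamma(t)$ as
  the origin of this plane. Among the vertices $i$ and the chords of
  length $1$, exactly one meets the plane, and it does so in the
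  origin. For each $d$, exactly one face of the form $\{i,b_d\}$ or
  $\{i,i+1,b_d\}$ meets the plane, and it does so in the ray
  $\R_{>0}\beta_d$.

  Every remaining face belongs to a unique chord $e$ of length at
  least $2$. It is the chord $e$ itself, one of the two triangles of
  type (T2) on $e$, or the triangle of type (T3) with longest side
  $e$. These four faces meet the plane if and only if $t$ is interior
  to $e$.

  Fix a page $d$, and let $e_1\subset\dotsb\subset e_r$ be its chords
  of length at least $2$ that have $t$ in their interior. They are
  consecutive on the page. Put $a_0=0$ and $a_l=\delta_{e_l}(t)$. The
  four faces that belong to $e_l$ meet the plane in
  \begin{itemize}
  \item the point $a_l$,
  \item the two rays $a_l+\R_{>0}\beta_{d-1}$ and
    $a_l+\R_{>0}\beta_d$,
  \item the open segment from $a_{l-1}$ to $a_l$.
  \end{itemize}
  For $l\geq2$ the last item holds because $e_{l-1}$ is a side of the
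  triangle. For $l=1$, the value $t$ is either the middle vertex of
  the triangle or interior to a side of length $1$. So the plane meets
  the union of the two shorter sides in the origin $a_0$.

  Now use $\beta_{d-1},\beta_d$ as a basis, so that $W_d$ is the open
  positive quadrant. By Lemma~\ref{lem:wedge}, both coordinates
  increase strictly along $a_0,a_1,\dotsc,a_r$. Hence the points and
  open segments in the list are disjoint pieces of the graph of a
  strictly increasing function on $[0,\infty)$. The rays in the first
  coordinate direction lie strictly below this graph, and those in the
  second direction lie strictly above it. Rays with the same direction
  lie on different lines. So all the sets coming from page $d$ are
  pairwise disjoint.

  Finally, all these sets are contained in $W_d$. They therefore miss
  the origin, the rays $\R_{>0}\beta_c$, and the sets coming from the
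  other pages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almostdisjoint}]
  Let $n=6u$ and $P=2u$. Consider the triangles
  \[
    \{2p-1,\;2q,\;b_{p+q}\},\qquad 1\leq p,q\leq P,\quad
    u+1\leq p+q\leq 3u .
  \]
  They are faces of $\asc{K}_P$ of type (T1) or (T2), and they use
  $2P+2u=n$ vertices. Any two vertices of such a triangle determine
  the third. By Proposition~\ref{prop:embedding} the triangles are
  thus pairwise almost disjoint. There are $P-|j|$ pairs $(p,q)$ with
  $p+q=P+1+j$, so their number is
  $\sum_{j=-u}^{u-1}(P-|j|)=3u^2=n^2/12$.
\end{proof}

\section{The Surfaces}
\label{sec:surfaces}

We now select a surface in $\asc{K}_P$. The point that needs care is
that every vertex link must be a single cycle. We achieve this by
using the vertices $1,\dotsc,2P$ in pairs. The link of $b_d$ will
spiral outwards through one vertex of each pair and return through the
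other.

\subsection{Cells}

We call $2p-1$ and $2p$ the \emph{twins} of \emph{index} $p$. A
\emph{cell} is a pair $(p,q)$ of indices with $1\leq p\leq q\leq P$.
Its \emph{width} is $q-p$, and we say that it lies on page $p+q$. To a
cell we assign the $4$-cycle
\begin{align*}
  Q(p,q)&=(2p-1,\;2p,\;2q-1,\;2q) &&\text{if } p<q,\\
  Q(p,p)&=(2p-2,\;2p-1,\;2p,\;2p+1) &&\text{if } 1<p<P .
\end{align*}
The cells $(1,1)$ and $(P,P)$ will not be used. Every side of $Q(p,q)$
has length $1$ or is a chord on page $p+q$.

Fix odd integers $d_0,d_1$ with $3\leq d_0<d_1\leq 2P-1$, and put
$m=d_1-d_0$.

\begin{definition}
  A set $X$ of cells on the pages $d_0,\dotsc,d_1$ is \emph{closed} if
  the following conditions hold:
  \begin{enumerate}[(C1)]
  \item It contains all cells of width at most $2$ on these pages.
  \item If it contains $(p,q)$, then it contains every cell $(p',q')$
    on these pages with $p\leq p'\leq q'\leq q$.
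  \end{enumerate}
\end{definition}

Let $X$ be closed, and let $X_d$ be the set of its cells on page $d$.
We add sets of edges modulo $2$ and put
\[
  Z_d=\sum_{(p,q)\in X_d}Q(p,q)\qquad(d_0\leq d\leq d_1).
\]
For odd $d$ this is a disjoint union of $4$-cycles. For $d=2c$, both
$(c,c)$ and $(c-1,c+1)$ belong to $X_d$. Their $4$-cycles add up to
the hexagon
\begin{equation}\label{eq:hexagon}
  (2c-3,\;2c-2,\;2c-1,\;2c,\;2c+1,\;2c+2),
\end{equation}
and $Z_d$ is the disjoint union of this hexagon and the remaining
$4$-cycles. In both cases the vertices of $Z_d$ are exactly the twins
of the indices that occur in $X_d$.

\begin{definition}
  The complex $\asc{S}(X)$ consists of the following triangles and
  their faces:
  \begin{itemize}
  \item $\{i,k,b_d\}$ for $d_0\leq d<d_1$ and $[i,k]\in Z_d+Z_{d+1}$;
  \item $\{2p-1,2p,2q\}$ and $\{2p,2q-1,2q\}$ for
    $(p,q)\in X_{d_0}\cup X_{d_1}$.
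  \end{itemize}
\end{definition}

The triangles of the first kind have type (T1) or (T2). For those of
the second kind we have $p<q$, as $d_0$ and $d_1$ are odd. They fill
the $4$-cycle $Q(p,q)$, and they have type (T3) because $[2p,2q-1]$,
$[2p,2q]$, $[2p-1,2q]$ are consecutive chords of page $p+q$. Hence
$\asc{S}(X)$ is a subcomplex of $\asc{K}_P$.

\begin{remark}
  As an example, take $P=4$, $d_0=3$, $d_1=7$, and all eight cells on
  these pages. Then $\asc{S}(X)$ consists of the triangles $124$,
  $234$, $568$, $678$ and the cones from $b_3,b_4,b_5,b_6$ over the
  cycles
  \[
    (1,4,5,6),\quad(1,6,3,2,7,8),\quad(1,2,7,6,3,8),\quad(3,4,5,8),
  \]
  respectively. This is a torus with $12$ vertices.
\end{remark}

\subsection{Vertex Links}

\begin{lemma}\label{lem:linkb}
  For $d_0\leq d<d_1$, the link of $b_d$ in $\asc{S}(X)$ is a cycle of
  length $2(|X_d|+|X_{d+1}|-1)$. It contains at least one twin of each
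  index that occurs in $X_d\cup X_{d+1}$.
\end{lemma}

\begin{proof}
  The link is $Z_d+Z_{d+1}$. Let $2c$ be the even one of the numbers
  $d$ and $d+1$. Define the sequence $p_0,p_1,p_2,\dotsc$ as
  \begin{align*}
    &c,\;c+1,\;c-1,\;c+2,\;c-2,\;\dotsc &&\text{if } d=2c,\\
    &c,\;c-1,\;c+1,\;c-2,\;c+2,\;\dotsc &&\text{if } d=2c-1 .
  \end{align*}
  On the pages $d$ and $d+1$, the only cell of width $0$ is $(c,c)$,
  and the only possible cell of width $j\geq1$ has the indices
  $p_{j-1}$ and $p_j$. These cells are nested. As $X$ is closed,
  $X_d\cup X_{d+1}$ consists of the cells of widths $0,\dotsc,r$, where
  $r=|X_d|+|X_{d+1}|-1\geq2$.

  The $4$-cycles of the cells of widths $1,\dotsc,r$ form a ladder
  with the disjoint rungs $[2p_j-1,2p_j]$, $0\leq j\leq r$. Their sum
  is the outer cycle $L$ of the ladder. It has length $2r+2$ and
  contains all edges of the ladder except the inner rungs.

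  It remains to add $Q(c,c)$. Its side $[2c-1,2c]$ is the first rung,
  and its side $[2c-2,2c+1]$ is a side of $Q(c-1,c+1)$. Both lie in
  $L$. Its other two sides are $[2c,2c+1]$ and $[2c-2,2c-1]$. The
  first lies in $L$ exactly if $d=2c$, and the second exactly if
  $d=2c-1$. So adding $Q(c,c)$ replaces a path of three edges of $L$
  by one new edge. The result is a cycle of length $2r$. The two
  vertices that are lost are $2c,2c+1$ or $2c-2,2c-1$, and in either
  case they have different indices.
\end{proof}

\begin{lemma}\label{lem:linki}
  Let $p$ be an index that occurs in $X$, and let $i$ and $i'$ be its
  twins, in either order. The link of $i$ in $\asc{S}(X)$ is a cycle
  that contains $i'$.
\end{lemma}

\begin{proof}
  By (C2), the pages $d$ for which $p$ occurs in $X_d$ form an
  interval $s_0\leq d\leq s_1$. Indeed, if $q_1<q<q_2$, then the
  interval between $p$ and $q$ is contained in the one between $p$ and
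  $q_1$ or in the one between $p$ and $q_2$.

  For $s_0\leq d\leq s_1$ the vertex $i$ has two neighbors in $Z_d$.
  One is $i'$; call the other $y_d$. Writing $q=d-p$, we read off from
  the $4$-cycles and from \eqref{eq:hexagon} that
  \begin{align*}
    \text{for } i=2p:\quad
    y_d&=\begin{cases}
      2p+1 & \text{if } p\leq q\leq p+2,\\
      2q-1 & \text{otherwise,}
    \end{cases}\\
    \text{for } i=2p-1:\quad
    y_d&=\begin{cases}
      2p-2 & \text{if } p-2\leq q\leq p,\\
      2q & \text{otherwise.}
    \end{cases}
  \end{align*}
  Thus $y_d$ is non-decreasing in $d$, and it takes different values
  on different odd pages. Its parity is opposite to that of $i$.

  Let $s_0\leq d<s_1$. The edge $\{i,i'\}$ cancels in $Z_d+Z_{d+1}$.
  So the triangles at $b_d$ contribute the path $y_d,b_d,y_{d+1}$ to
  the link of $i$ if $y_d\neq y_{d+1}$, and nothing otherwise. By
  monotonicity these pieces form a simple path from $y_{s_0}$ to
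  $y_{s_1}$, possibly a single vertex. It avoids $i'$.

  The rest of the link comes from the two ends of the interval. If
  $s_0>d_0$, the triangles at $b_{s_0-1}$ contribute the path
  $i',b_{s_0-1},y_{s_0}$. If $s_0=d_0$, the filled $4$-cycle on page
  $d_0$ contributes a path from $i'$ to $y_{s_0}$. This is a single
  edge if $i$ is odd, and it has the one inner vertex $2(d_0-p)$ if
  $i$ is even. In the same way we obtain a path from $y_{s_1}$ to
  $i'$, through $b_{s_1}$ if $s_1<d_1$ and from the filled $4$-cycle
  on page $d_1$ otherwise.

  The inner vertices of these two end paths are different from each
  other, from $i'$, and from the vertices of the middle path. For
  $2(d_0-p)$ and $2(d_1-p)$ the last two assertions follow from
  parity. If both end paths are single edges, then $s_0=d_0$ and
  $s_1=d_1$ are different odd pages, so $y_{s_0}\neq y_{s_1}$. Hence
  the three paths form a simple cycle of length at least $3$.
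\end{proof}

\subsection{The Genus}

\begin{lemma}\label{lem:genus}
  Let $X$ be closed, and let $P(X)$ be the number of indices that
  occur in $X$. Then $\asc{S}(X)$ is a surface with $2P(X)+m$ vertices
  and genus
  \[
    g(X)=|X|-P(X)-m+1 .
  \]
\end{lemma}

\begin{proof}
  By Lemmas~\ref{lem:linkb} and~\ref{lem:linki}, $\asc{S}(X)$ is a
  closed $2$-manifold with the stated number of vertices. Twins are
  adjacent, and $b_d$ is adjacent to a twin of each index occurring in
  $X_d\cup X_{d+1}$. As no $X_d$ is empty, $\asc{S}(X)$ is connected.
  It is orientable because it embeds in $\R^3$ by
  Proposition~\ref{prop:embedding}. The number of its triangles is
  \[
    F=2|X_{d_0}|+2|X_{d_1}|
      +\sum_{d=d_0}^{d_1-1}2\bigl(|X_d|+|X_{d+1}|-1\bigr)
     =4|X|-2m .
  \]
  So its Euler characteristic is $2P(X)+m-F/2=2\bigl(P(X)+m-|X|\bigr)$,
  which gives the genus.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surfaces}]
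  Put $d_0=P+1-u$ and $d_1=P+1+u$. These numbers are odd, they satisfy
  $3\leq d_0<d_1\leq 2P-1$, and $m=2u$. For every closed set $X$ the
  surface $\asc{S}(X)$ has at most $2P+2u$ vertices.

  First let $X$ consist of all cells on the pages $d_0,\dotsc,d_1$.
  The number of ordered pairs of indices with sum in this range is
  \[
    \sum_{j=-u}^{u}(P-|j|)=(2u+1)P-u(u+1),
  \]
  and $u$ of these pairs have equal entries. Hence
  $|X|=\frac12\bigl((2u+1)P-u^2\bigr)$. All $P$ indices occur on page
  $P+1$. Lemma~\ref{lem:genus} now gives $g(X)=G$.

  Next we delete cells one at a time, always one of largest width,
  until only the cells of width at most $2$ remain. The set stays
  closed. In each step $|X|$ drops by one and $P(X)$ does not grow, so
  the genus drops by at most one. At the end there is one cell on each
  of the $u+1$ odd pages and there are two on each of the $u$ even
  pages. The indices that occur are the $u+2$ integers from
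  $(d_0-1)/2$ to $(d_1+1)/2$. The final genus is therefore
  $(3u+1)-(u+2)-2u+1=0$. So every genus between $0$ and $G$ occurs
  along the way.
\end{proof}

\section{Minimal Vertex Triangulations}
\label{sec:minimal}

Realizable triangulations of large genus exist, but there are
comparatively few of them. The next proposition uses the standard
method of counting geometric complexes by their order type and a
low-dimensional skeleton; compare \cite{Dey}, \cite{DS}, and the
introduction of \cite{NSW}.

\begin{proposition}\label{prop:count}
  The number of realizable triangulated surfaces with vertex set
  $\{1,\dotsc,n\}$ is at most $2^{O(n^2)}$.
\end{proposition}

\begin{proof}
  A small perturbation puts the vertices of an embedded surface in
  general position. By the theorem of Goodman and Pollack \cite{GP}
  and Alon \cite{Alon}, configurations of $n$ labeled points in
  general position in $\R^3$ have only $2^{O(n\log n)}$ different
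  chirotopes, that is, lists of orientations of all quadruples. Fix
  the chirotope and the graph $H$ of the surface; there are at most
  $2^{\binom n2}$ choices for $H$.

  Let $T$ be the set of $3$-cliques of $H$ whose convex hull is not
  met by any vertex-disjoint edge of $H$. The chirotope determines all
  Radon partitions of five points, so $T$ depends only on the fixed
  data. It contains all triangles of the surface.

  The members of $T$ at a vertex $v$ cut out arcs on a small sphere
  around $v$. Suppose that the arcs of two members $\{v,a,b\}$ and
  $\{v,a',b'\}$ meet other than in a common endpoint. By general
  position $a,b,a',b'$ are distinct. Some ray from $v$ meets both
  segments $ab$ and $a'b'$, and the intersection point nearer to $v$
  lies in both triangles. This contradicts the definition of $T$. So
  the arcs form a simple plane graph on $n-1$ points, which has at
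  most $3(n-3)$ edges. Summing over $v$ gives $|T|\leq n(n-3)$. This
  leaves at most $2^{n(n-3)}$ choices for the surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almostall}]
  Grannell and Knor \cite{GK10,GK12} proved that there are a constant
  $a>0$ and infinitely many $n$ for which the complete graph $K_n$ has
  at least $n^{an^2}$ non-isomorphic triangular embeddings in an
  orientable surface. This surface has genus $g=(n-3)(n-4)/12$, so
  $n=\nmin(g)$. By Proposition~\ref{prop:count}, the proportion of
  realizable types among the minimal vertex triangulations of this
  genus is at most $2^{O(n^2)}n^{-an^2}$, which tends to $0$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have determined the order of magnitude of $\ngeo(g)$, but not the
constant. The largest genus of a polyhedral surface with $n$ vertices
lies between $n^2/24-O(n)$ and $n^2/12$. Subcomplexes of $\asc{K}_P$
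of the kind used here cannot reach the upper bound. Apart from $O(n)$
edges their graphs are tripartite, the three classes being the odd
vertices, the even vertices, and the $b_d$.

In particular, it remains open whether $\ngeo(g)>\nmin(g)$ for all
$g\geq6$, as expected in \cite{Schewe}, and whether any triangulated
surface with a complete graph on more than $12$ vertices is
realizable. Theorem~\ref{thm:almostall} excludes almost all candidates
along an infinite sequence of genera, but not all of them.
Theorem~\ref{thm:main} shows that an obstruction to all of them would
have to detect the constant in front of $n^2$: quadratic growth of the
genus does not by itself prevent a realization.

Finally, the coordinates \eqref{eq:coordinates} are rational numbers
with $O(n\log n)$ digits, and our proof relies on their exponential
spacing. We do not know whether quadratic genus is possible with
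integer coordinates bounded by a polynomial in $n$.

\end{document}
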